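\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fsl}{\mathfrak{sl}}
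\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Hur}{\operatorname{Hur}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gr}{\operatorname{Gr}}

\title{Braid actions of racks and the unirationality of hexagonal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Yang-Baxter operator $c_Q$ of a finite rack $Q$ lets the braid group act on $Q^b$, and each orbit defines an algebraic variety covering the configuration space of $b$ points. For the quandle of transpositions in $S_n$ these are the Hurwitz spaces of $n$-sheeted coverings of the line. Their unirationality is classical for $n\le 5$, but for $n=6$ it was known in finitely many genera only. Our main result is that for $n=6$ the variety is rational in every genus $g\ge 25$. Together with earlier work in small genus, this shows that the moduli space of hexagonal curves is unirational in all genera. The proof realizes six-sheeted coverings as $E_8$-bundles on $\PP^1\times\PP^1$ that are invariant under the icosahedral group.
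\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Motivation and background}

A rack is a set $Q$ with an operation $(x,y)\mapsto x^y$ such that $c_Q(x,y)=(y,x^y)$ is a bijective solution of the Yang-Baxter equation. The braid group $B_b$ then acts on $Q^b$, see Brieskorn \cite{Brieskorn}. Eisermann \cite{Eisermann} proved that if distinct elements of $Q$ act differently, then every deformation of the linearized operator is equivalent to a diagonal one, which merely multiplies $c_Q$ by a rack cocycle. This applies to the quandle $Q_n$ of transpositions in the symmetric group $S_n$, for $n\ge3$. Up to scalar factors we are thus left with the permutation action itself, and one would like to understand it for an arbitrary number of strands.

This is a geometric problem. The group $B_b$ is the fundamental group of the space $\Conf_b$ of $b$-element subsets of $\C$. Every orbit in $Q^b$ defines a finite covering of $\Conf_b$, hence an algebraic variety, whose cohomology is that of $B_b$ with coefficients in the corresponding summand of the Yang-Baxter representation. For $Q_n$ one obtains the Hurwitz spaces of simply branched $n$-sheeted coverings of $\PP^1$.

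Our knowledge changes abruptly between five and six letters. On the algebraic side, the Nichols algebra of $c_{Q_n}$, twisted by a sign cocycle, is finite-dimensional for $n\le5$ \cite{FK,MS}. Andruskiewitsch, Angiono, Heckenberger, Lentner, Reiher and Vendramin \cite{AAHLRV} have recently shown that it is infinite-dimensional for $n\ge6$; see also Zhang \cite{Zhang}, and see \cite{ETW} for the connection with Hurwitz spaces.

On the geometric side, for $n\le5$ the Hurwitz spaces are unirational in every genus, by work of Petri, B.~Segre, and Arbarello--Cornalba \cite{AC}. In other words, the general curve of gonality at most five can be written down with free parameters. For $n=6$ the best result is due to Gei\ss\ \cite{Geiss}, who proved unirationality for
\begin{equation}\label{eq:Geiss}
5\le g\le 28 \quad\text{and}\quad g=30,31,33,35,36,40,45 .
\end{equation}
Further isolated cases with $n\ge7$ are collected in \cite{ST}. To our knowledge, there was no $n\ge6$ for which unirationality was known in infinitely many genera.

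\subsection{The quandle of transpositions on six letters}

In this article we settle the case $n=6$. All varieties are defined over $\C$.

\begin{notation}[Hurwitz spaces]
Let $b=2g+10$ with $g\ge0$. We write $\Omega_b\subset Q_6^b$ for the set of tuples that generate $S_6$ and have product $1$. By a theorem of Clebsch \cite{Clebsch} this is a single braid orbit. The associated covering $\Hur_b\to\Conf_b$ is therefore an irreducible variety of dimension $b$. Its points are the connected six-sheeted coverings of $\PP^1$ that are simply branched over $b$ points of $\C$, together with a numbering of the fibre over $\infty$. The covering curve has genus $g$.
\end{notation}

\begin{theorem}\label{thm:Main}
The variety $\Hur_{2g+10}$ is rational whenever $g+5$ belongs to the semigroup generated by $6$, $10$ and $15$. In particular it is rational for every $g\ge25$.
\end{theorem}

The hypothesis says that we can write
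\begin{equation}\label{eq:b}
b=60k+30\rho_2+20\rho_3+12\rho_5 \qquad\text{with } k\ge0 \text{ and } 0\le\rho_r<r .
\end{equation}
The coefficients are the sizes of the orbits of the icosahedral group on the sphere. Theorem \ref{thm:Precise} gives an explicit birational model in these terms.

Forgetting the numbering, we obtain a dominant map from $\Hur_{2g+10}$ to the usual Hurwitz space $\mathcal H_{g,6}$, and from there to the locus $\mathcal M^1_{g,6}\subset\mathcal M_g$ of curves with a pencil of degree six. The genera $5\le g\le24$ are covered by \eqref{eq:Geiss}, and we conclude:

\begin{corollary}\label{cor:Main}
The Hurwitz space $\mathcal H_{g,6}$ and the hexagonal locus $\mathcal M^1_{g,6}$ are unirational for every $g\ge5$.
\end{corollary}

\subsection{Coverings as equivariant bundles}

Coverings of degree $3$, $4$ and $5$ are parametrized by prehomogeneous vector spaces, which occur in gradings of $G_2$, $F_4$ and $E_8$ \cite{WY,Bhargava}. For degree six we replace the vector space by a moduli problem for bundles.

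Borovik \cite{Borovik} found an icosahedral subgroup $\Gamma\subset E_8(\C)$ whose centralizer is $S_6$. Let $X$ and $Y$ be projective lines, with $\Gamma$ acting on $Y$. The trivial $E_8$-bundle on $Y$ then has a $\Gamma$-equivariant structure with automorphism group $S_6$. An equivariant bundle on $X\times Y$ with this general fibre over $X$ defines an $S_6$-covering of $X$, branched where the bundle jumps. The same bundle can also be described by its jumps over $Y$. In that direction there is no monodromy, and the jumps can be prescribed freely. The first description gives the Hurwitz space, the second gives the parameters.

\begin{remark}
Describing framed bundles by their jumping lines is a familiar technique in the theory of instantons, see Atiyah \cite{Atiyah} and the factorization property of Braverman--Finkelberg--Gaitsgory \cite{BFG}. The rigidity of $\Gamma\subset E_8(\C)$ was studied by Lusztig \cite{Lusztig}, and moduli of bundles on a line with an open point underlie Yun's rigid automorphic data \cite{Yun}. What we add is the link between these objects and six-sheeted coverings, and the comparison of the two rulings.
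\end{remark}

\subsection{How this article is organized}

Section \ref{sec:Group} locates the quandle $Q_6$ inside $E_8$. Section \ref{sec:Jump} analyzes jumping lines, and Section \ref{sec:Family} constructs a rational family of equivariant bundles. Section \ref{sec:Coverings} identifies this family birationally with the Hurwitz space. Examples and open questions follow in Sections \ref{sec:Examples} and \ref{sec:Questions}.

\section{The icosahedral group in $E_8$}\label{sec:Group}

\begin{notation}
Let $G=E_8(\C)$, with Lie algebra $\fg$. The root vectors form one orbit $N\subset\fg$ of dimension $58$. It is the punctured cone over a flag variety, hence rational. By a \emph{root subgroup} we mean a subgroup $J\cong\SL_2$ generated by two opposite root groups. Its central involution $z$ has centralizer $J\cdot L$, where $L$ is of type $E_7$ and $J\cap L=\{1,z\}$. In particular $z$ determines $J$. We have an orthogonal decomposition
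\begin{equation}\label{eq:Branching}
\fg=\fj\oplus\fl\oplus(\C^2\otimes\C^{56}).
\end{equation}
\end{notation}

\subsection{Borovik's subgroup}

We shall use the following result, see Borovik \cite{Borovik}, Liebeck--Seitz \cite{LS} and Cohen--Griess \cite{CG}.

\begin{theorem}\label{thm:Borovik}
The group $G$ contains a subgroup $\Gamma\cong A_5$ whose centralizer $C$ is isomorphic to $S_6$ and whose normalizer contains $\Gamma\times C$ with index $2$.
\end{theorem}

In particular $\fg^\Gamma=0$. We fix a faithful action of $\Gamma$ on $Y=\PP^1$ and denote by $\tilde\Gamma\subset\SL_2$ the binary icosahedral group above it. This makes $\fsl_2$ an irreducible $\Gamma$-module.

The action on $Y$ is free apart from three orbits, of sizes $60/r$ for $r=2,3,5$. In each of them we choose a point $y_r$ and a generator $\gamma_r$ of its stabilizer. We also choose a coordinate $u_r$ on $Y$ that vanishes at $y_r$ and satisfies $u_r\circ\gamma_r=\zeta_r u_r$, where $\zeta_r$ is a primitive $r$th root of unity.

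\begin{lemma}\label{lem:Eigen}
The centralizer of $\gamma_r$ in $G$ is connected and semisimple. The eigenspace of $\gamma_r$ in $\fg$ for the eigenvalue $\zeta_r^{-1}$ contains a rational variety $N_r\subset N$ of dimension $60/r-1$.
\end{lemma}

\begin{proof}
The permutation character of $\Gamma$ on the three special orbits equals $62$ at the identity and $2$ elsewhere. Pairing it with the character of $\fg$ yields
\[
\dim\fg^{\gamma_2}+\dim\fg^{\gamma_3}+\dim\fg^{\gamma_5}=248+2\dim\fg^\Gamma=248 .
\]
By the classification of elements of finite order \cite[\S8.6]{Kac}, the centralizers of elements of order $2,3,5$ have dimension at least $120,80,48$, with equality only for the types $D_8$, $A_8$, $A_4A_4$. Thus equality holds in all three cases. The centralizers are connected because $G$ is simply connected.

In these three gradings every eigenspace with eigenvalue $\ne1$ is irreducible under the centralizer. Up to dualizing or exchanging factors, it is the half-spin module, $\Lambda^3\C^9$, or $\C^5\otimes\Lambda^2\C^5$, respectively. Let $N_r$ be the orbit of highest weight vectors. These are root vectors of $\fg$, since the centralizer contains a maximal torus. The variety $N_r$ is the punctured cone over the spinor variety of $D_8$, over $\Gr(3,9)$, or over $\PP^4\times\Gr(2,5)$. These have dimension $28$, $18$ and $10$.
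\end{proof}

\subsection{Reflections}

\begin{definition}
An element $a\in C$ is a \emph{reflection} if it is the central involution of a root subgroup $J_a$ whose Lie algebra $\fj_a$ is isomorphic to $\fsl_2$ as a $\Gamma$-module.
\end{definition}

Here $\Gamma$ preserves $\fj_a$ because it commutes with $a$. By Schur's lemma there is a unique $\Gamma$-equivariant isomorphism of Lie algebras $\iota_a\colon\fsl_2\to\fj_a$. The existence of reflections will come out of Proposition \ref{prop:Monodromy}, whose proof of this point does not use the next two lemmas. We assume it for the rest of this section.

\begin{lemma}\label{lem:Class}
For a suitable isomorphism $C\cong S_6$, the reflections are exactly the transpositions.
\end{lemma}

\begin{proof}
The reflections form a union of conjugacy classes of $C$. Let $\nu$ be an element of the normalizer of $\Gamma$ outside $\Gamma\times C$. It induces an outer automorphism of $\Gamma$, which exchanges the two irreducible modules of dimension three. Conjugation by $\nu$ therefore maps each reflection to an involution of $C$ that is not a reflection.

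The classes of involutions in $S_6$ have sizes $15,45,15$. It follows that $\nu$ exchanges the two classes of size $15$, and that the reflections form exactly one of them. Composing with an outer automorphism of $S_6$ if necessary, we obtain the claim.
\end{proof}

From now on we identify $C$ with $S_6$ in this way. The Killing form defines a $C$-invariant symmetric bilinear form on $M=\Hom_\Gamma(\fsl_2,\fg)$, which we normalize by $\langle\iota_a,\iota_a\rangle=1$. The following inequality distinguishes six letters from fewer.

\begin{lemma}\label{lem:Gram}
Let $I\subset\{1,\dots,6\}$ be a proper subset, and let $m_I=\sum\iota_a$ be the sum over all transpositions $a$ of $I$. Then $\langle m_I,\iota_a\rangle>0$ for each of these transpositions.
\end{lemma}

\begin{proof}
Choose a compact real form $\mathfrak k$ of $\fg$ that is stable under the finite group $\Gamma\times C$. Complex conjugation preserves the ideal $\fj_a$ of $\fg^a$. By its uniqueness, $\iota_a$ maps the $\Gamma$-stable compact form of $\fsl_2$ into $\mathfrak k$. Hence the Gram matrix of the fifteen vectors $\iota_a$ is real and positive semidefinite.

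If $a\ne a'$ commute, then $a'\iota_a=\iota_a$, so $\fj_a\subset\fg^{a'}$ normalizes $\fj_{a'}$. By symmetry $[\fj_a,\fj_{a'}]\subset\fj_a\cap\fj_{a'}$, and this intersection of distinct irreducible $\Gamma$-modules is zero. Since $\fj_a$ is perfect, we find $\langle\iota_a,\iota_{a'}\rangle=0$.

All non-commuting pairs of transpositions are conjugate, so they have the same product $\alpha$. The sum of all fifteen vectors has square norm $15(1+8\alpha)$, whence $\alpha\ge-1/8$. This gives
\[
\langle m_I,\iota_a\rangle=1+2(|I|-2)\alpha\ \ge\ \frac{6-|I|}{4}\ >\ 0. \qedhere
\]
\end{proof}

\section{Bundles and jumping lines}\label{sec:Jump}

\begin{notation}
A \emph{bundle} $\cE$ is a principal $G$-bundle, and $\ad\cE$ is its adjoint vector bundle. \emph{Equivariant} always refers to $\Gamma$. Let $X=\PP^1$, with coordinate $t$ and trivial $\Gamma$-action. The surface $X\times Y$ is ruled by the \emph{vertical lines} $Y_x=\{x\}\times Y$ and by the \emph{horizontal lines} $X_y=X\times\{y\}$. A line is \emph{jumping} for $\cE$ if the restriction of $\cE$ to it is non-trivial.
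\end{notation}

\subsection{Bundles on the line}\label{sub:Line}

By Grothendieck's theorem a bundle on $\PP^1$ is classified by its \emph{type}, a dominant cocharacter $\lambda$. We have $\ad\cE=\cO^8\oplus\bigoplus_\alpha\cO(\langle\alpha,\lambda\rangle)$, summed over the roots, and so
\[
h^1(\ad\cE(-1))=\sum_{\alpha>0}\langle\alpha,\lambda\rangle .
\]
On the fundamental coweights this sum takes the values $92$, $136$, $182$, $270$, $220$, $168$, $114$, $58$. Hence it equals $58$ for the highest coroot $\theta$, and it is at least $92$ for every other $\lambda\ne0$.

\begin{lemma}\label{lem:Xi}
Every non-trivial equivariant bundle $\cE$ on $Y$ has a non-zero section $\xi\in H^0(\ad\cE)^\Gamma$ such that $[\xi,\cdot\,]$ is invertible on $H^1(\ad\cE)$.
\end{lemma}

\begin{proof}
Consider the sections $\xi$ for which $[\xi,\cdot\,]$ acts as multiplication by $j$ on the Harder-Narasimhan subquotient of $\ad\cE$ of slope $j$, for every $j$. They form a $\Gamma$-stable affine space, which contains the section given by $\lambda$ and does not contain $0$. Averaging yields an invariant point $\xi$. Only slopes $j\le-2$ contribute to $H^1$.
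\end{proof}

Let $\cP=Y\times G$ be the trivial bundle with the action $\gamma(y,g)=(\gamma y,\gamma g)$. Its group of equivariant automorphisms is $C$.

Consider an equivariant bundle $\cE$ on $B\times Y$, with $B$ connected, all of whose fibres over $B$ are trivial as bundles. It is pulled back from a bundle on $B$, on which $\Gamma$ acts by automorphisms. Homomorphisms $\Gamma\to G$ are rigid up to conjugation, so if one fibre is isomorphic to $\cP$ then all are. The isomorphisms from $\cP$ to the fibres then form a principal $C$-covering $\tilde B\to B$, and
\begin{equation}\label{eq:Flat}
\cE=(\tilde B\times\cP)/C .
\end{equation}
In particular $\ad\cE$ is a flat bundle with fibre $\fg$ and monodromy in $C$.

\subsection{Charge and weights}

The \emph{charge} of a bundle $\cE$ on $X\times Y$ is $c_2(\ad\cE)/60$. Suppose that $\cE$ is trivial on a general vertical line, and let $\pi\colon X\times Y\to X$ be the projection. Then $\pi_*\ad\cE(0,-1)$ vanishes and $R^1\pi_*\ad\cE(0,-1)$ is a torsion sheaf. We call its length at $x$ the \emph{weight} of the line $Y_x$.

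By Riemann-Roch we have $\chi(\ad\cE(0,-1))=-c_2(\ad\cE)$, so that
\begin{equation}\label{eq:Weights}
\text{the sum of the weights is $60$ times the charge.}
\end{equation}
The fibre of the torsion sheaf at $x$ is $H^1(Y_x,\ad\cE(-1))$. Only jumping lines have non-zero weight. This weight is at least $58$, and it is at least $92$ unless the type is $\theta$. The same holds for horizontal lines if $\cE$ is trivial on a general one.

\subsection{The simplest jump}

Let $E_s$ be the extension of $\cO(1)$ by $\cO(-1)$ on $Y$ whose class is $s$ times that of the tautological sequence $0\to\cO(-1)\to\cO^2\to\cO(1)\to0$. This is an $\SL_2$-equivariant family with trivial determinant, parametrized by $s\in\C$.

For $s\ne0$, a choice of $\sqrt s$ gives an $\SL_2$-equivariant unimodular isomorphism $\cO^2\to E_s$, which multiplies the subbundle by $\sqrt s$ and the quotient by $1/\sqrt s$. In this trivialization the sections that are regular at $s=0$ form the sheaf
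\begin{equation}\label{eq:Lattice}
\sqrt s\;\cO^2+\tfrac1{\sqrt s}\;\cO(-1).
\end{equation}

Identify $\SL_2$ with a root subgroup $J$, and let $\cR_s$ be the bundle induced from $E_s$. The group $L$ acts on it by automorphisms. Each homomorphism $\psi\colon\tilde\Gamma\to L$ with $\psi(-1)=z$ combines with the action of $\tilde\Gamma\subset\SL_2$ to an action of $\Gamma$. We denote the resulting equivariant family by $\cR^\psi$.

\begin{lemma}\label{lem:Local}
Let $\Delta$ be a small disc and let $\cE$ be an equivariant bundle on $\Delta\times Y$. Suppose that the central fibre has type $\theta$ and all other fibres are isomorphic to $\cP$. Then the weight of the central fibre is a positive multiple of $60$. If it equals $60$, then the following hold.
\begin{enumerate}
\item The monodromy around the centre is a reflection $a$.
\item Every isomorphism between two such equivariant bundles over the punctured disc extends over $\Delta$.
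\item Let $y\in Y$ and let $n\in\fsl_2$ be a nilpotent matrix whose image is the line $y$. If $m\in M$ is fixed by $a$, then the flat section of $\ad\cE$ with value $m(n)$ extends over $\Delta\times\{y\}$. If all values of the extended section are conjugate under $G$, then $\langle m,\iota_a\rangle=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Normal form.}
As a bundle, the central fibre is $\cR_0$. Its automorphism group is $U\rtimes(\Gm\cdot L)$ with $U$ unipotent. An equivariant structure on it is thus a lifting of $\Gamma$ to the group
\[
U\rtimes\bigl((\tilde\Gamma\times\Gm\cdot L)/\langle(-1,z)\rangle\bigr).
\]
Since $\Gamma$ is finite, the lifting is conjugate under $U$ into the second factor. It is then given by some $\psi\colon\tilde\Gamma\to\Gm\cdot L$ with $\psi(-1)=z$, and $\psi$ has values in $L$ because $\tilde\Gamma$ is perfect. So the central fibre is $\cR^\psi_0$.

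The space $H^1(\ad\cR_0)=H^1(\cO(-2))$ is spanned by the Kodaira-Spencer class of the parameter $s$, and deformations of bundles on a curve are unobstructed. Hence $\cR^\psi$ is a versal equivariant deformation. Near the centre, $\cE$ is therefore its pull-back by a function $s$ on $\Delta$ with $s(0)=0$.

\emph{The weight.}
By \eqref{eq:Branching} we have $\ad\cR_s=\fsl(E_s)\oplus\cO^{133}\oplus E_s^{56}$. The first cohomology of $E_s(-1)$ is the cokernel of the map $H^0(\cO)\to H^1(\cO(-2))$, which is multiplication by $s$. That of $\fsl(E_s)(-1)$ is the cokernel of a map $\delta_s\colon H^0(\cO(1))\to H^1(\cO(-3))$ between planes. The map $\delta_1$ is bijective, and the isomorphism $E_1\to E_s$ shows that $\delta_s=s^2\delta_1$. The weight is thus $(56+4)\operatorname{ord}_0(s)$. We assume from now on that $s$ is a coordinate.

(1) For $s\ne0$ the fibre is the trivial bundle, with $\Gamma$ acting through $\tilde\gamma\cdot\psi(\tilde\gamma)\in J\cdot L$. Choosing an isomorphism with $\cP$ amounts to conjugating this homomorphism to the inclusion $\Gamma\subset G$. After this conjugation, $a=z$ is a reflection and $\iota_a$ is our identification of $\fsl_2$ with $\fj$. A turn around the centre changes the sign of $\sqrt s$, so the monodromy is $a$.

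(2) The extension \eqref{eq:Lattice} does not depend on the choice of the coordinate $s$. It is determined by $J_a$ and $\iota_a$, and hence by the monodromy.

(3) Since $m$ has values in $\fg^a=\fj\oplus\fl$, we have $m=\beta\iota_a+m'$, where $\beta=\langle m,\iota_a\rangle$ and $m'$ has values in $\fl$. Along $\Delta\times\{y\}$ the sheaf \eqref{eq:Lattice} has a unimodular frame $(v_1/\sqrt s,\sqrt s\,v_2)$ with $v_1\in y$. In this frame the flat section reads
\[
\eta+\beta s\,e ,
\]
with $\eta=m'(n)\in\fl$ and a constant $0\ne e\in\fj$. It is regular at $s=0$. If all its values are conjugate, then $\beta e$ is tangent to the orbit of $\eta$. But $[\fg,\eta]$ is orthogonal to the centralizer of $\eta$, which contains $\fj$. The Killing form is non-degenerate on $\fj$, so $\beta=0$.
\end{proof}

\section{Constructing a rational family}\label{sec:Family}

\subsection{Modifications}

A \emph{modification} along a finite union $D$ of parallel lines is a bundle on $X\times Y$ together with a trivialization outside $D$. Modifications along disjoint sets $D_i$ can be \emph{superposed}: we use the $i$th bundle on the complement of $\bigcup_{j\ne i}D_j$ and glue by the trivializations. The pieces can be recovered from the result, and their charges add by \eqref{eq:Weights}. A horizontal modification is called \emph{framed} if its trivialization extends along the line $Y_\infty$.

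Automorphisms of a trivial bundle on $\PP^1$ are constant. This implies the following principle, which also holds with parameters, and with the two rulings exchanged:
\begin{itemize}
\item[$(*)$] If a bundle is trivial on $X_y$ for all $y$ in an open set $V\subset Y$, then every trivialization on $\{\infty\}\times V$ extends uniquely to $X\times V$.
\end{itemize}

We let $\Gamma$ act on the trivial bundle $X\times\cP$. It then permutes the framed horizontal modifications, and an invariant modification is an equivariant bundle.

\subsection{Modifications at general points}

Let $u$ be a coordinate on $Y$, let $y,w\in\C$, and let $e\in N$. We glue the trivial bundles on $\{t\ne w\}$ and $\{u\ne y\}$ by the transition function
\begin{equation}\label{eq:Transition}
\exp\Bigl(\frac{e}{(t-w)(u-y)}\Bigr).
\end{equation}
The structure group reduces to a root subgroup. Near $(w,y)$ the corresponding bundle of rank two is the Koszul extension. It therefore extends across this point to a vector bundle $E$, with an exact sequence $0\to\cO\to E\to I_{(w,y)}\to0$. We call the induced bundle $\cI(y,w,e)$. The extension is unique, and \'etale locally on $N$ we can conjugate $e$ to a constant, so these bundles form an algebraic family.

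Since $c_2(E)=1$, we find $c_2(\ad\cI)=4+56$, so the charge is $1$. The two trivializations make $\cI$ a vertical modification along $t=w$ and also a horizontal modification along $u=y$. They agree on the lines $t=\infty$ and $u=\infty$. In particular the horizontal modification is framed.

Either of the two modifications determines $(y,w,e)$. Indeed, $y$ and $w$ are given by the jumping lines, the other trivialization is given by $(*)$, and $e$ is then read off from \eqref{eq:Transition}.

Now take $u=u_5$, so that the free locus $Y^\circ$ of $\Gamma$ lies in $\C$. For $\gamma\in\Gamma$ and $y\in Y^\circ$ the function $1/(\gamma^{-1}(u)-y)$ differs from $\gamma'(y)/(u-\gamma y)$ by a constant. This constant only affects the trivialization on $\{t\ne w\}$. Hence $\Gamma$ permutes the horizontal modifications $\cI(y,w,e)$ according to the action
\begin{equation}\label{eq:Action}
\gamma(y,w,e)=(\gamma y,\;w,\;\gamma'(y)\,\gamma e)\qquad\text{on}\quad W=Y^\circ\times\C\times N .
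\end{equation}

\begin{lemma}\label{lem:Rational}
The quotient $W/\Gamma$ is a rational variety of dimension $60$.
\end{lemma}

\begin{proof}
Its generic fibre over $Y/\Gamma\cong\PP^1$ is the twist of $\C\times N$ by a torsor under the connected group $\Gm\times G$. Over the function field of a curve such a torsor is trivial, by Steinberg's theorem \cite[Theorem 1.9]{Steinberg}.
\end{proof}

\subsection{Modifications at special points}

At the point $y_r$ we need to concentrate a charge $\rho_r<r$ on a single line. We achieve this by first working with the other ruling.

\begin{lemma}\label{lem:Special}
Let $0<\rho<r$. There is an algebraic family of framed modifications $\cF$ along $X_{y_r}$, of charge $\rho$ and invariant under $\gamma_r$, parametrized by tuples $(w_i,e_i)\in(\C\times N_r)^\rho$ with distinct $w_i$. Two tuples give the same modification if and only if they differ by a permutation.
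\end{lemma}

\begin{proof}
We use the coordinate $u=u_r$ and superpose the \emph{vertical} modifications $\cI(0,w_i,e_i)$. The result $\cF$ has charge $\rho$. Since $\gamma_re_i=\zeta_r^{-1}e_i$, the transition functions \eqref{eq:Transition} are compatible with $\gamma_r$, so that $\gamma_r$ acts on $\cF$. The trivialization of $\cF$ extends along the line $u=\infty$, which is therefore not jumping.

A jumping horizontal line other than $u=0$ would belong to an orbit of $r$ such lines. Their total weight would be at least $58r$, which exceeds $60(r-1)\ge60\rho$. This contradicts \eqref{eq:Weights}. By $(*)$, the trivialization on $Y_\infty$ thus extends uniquely to $\{u\ne0\}$. This makes $\cF$ a framed horizontal modification, invariant under $\gamma_r$ by uniqueness.

Conversely, the $w_i$ are the positions of the vertical jumping lines. The two trivializations agree on $u=\infty$, so by $(*)$ the horizontal modification determines the vertical one. The pieces of the latter determine the $e_i$.
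\end{proof}

\subsection{The family}

Fix $b>0$ of the form \eqref{eq:b}. Let
\[
T\ \subset\ W^k\times\prod_{r=2,3,5}(\C\times N_r)^{\rho_r}
\]
be the open set on which the $k$ points of $Y^\circ$ lie in distinct orbits and, for each $r$, the $\rho_r$ numbers $w_i$ are distinct. It is irreducible, and Lemma \ref{lem:Eigen} shows that
\[
\dim T=60k+30\rho_2+20\rho_3+12\rho_5=b .
\]
The finite group $\Pi=(\Gamma^k\rtimes S_k)\times S_{\rho_2}\times S_{\rho_3}\times S_{\rho_5}$ acts on $T$.

A point $\tau\in T$ specifies $k$ horizontal modifications $\cI(y,w,e)$, and one modification $\cF$ for each $r$ with $\rho_r>0$. Let $\cE_\tau$ be the superposition of all their distinct $\Gamma$-translates.

\begin{proposition}\label{prop:Family}
The $\cE_\tau$ form an algebraic family of equivariant bundles of charge $b$. Each is trivial on a general horizontal line and carries a \emph{framing} $\cE_\tau|_{Y_\infty}\cong\cP$. Two members are isomorphic as framed equivariant bundles if and only if their parameters lie in the same $\Pi$-orbit.
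\end{proposition}

\begin{proof}
Only the necessity of the last condition remains to be shown. The framed bundle determines its horizontal jumping lines and, by $(*)$, the trivialization outside them. It thus determines each piece of the superposition, and we have seen that the pieces determine their parameters.
\end{proof}

\section{From bundles to coverings}\label{sec:Coverings}

Let $D_\tau\subset\C$ be the finite set of points $x$ for which $Y_x$ is a jumping line of $\cE_\tau$. According to \S\ref{sub:Line}, we obtain a principal $S_6$-covering of $X\smallsetminus D_\tau$, and the framing is a base point over $\infty$. We shall prove that for general $\tau$ this covering is a general point of $\Hur_b$.

\subsection{The family is complete}

Framed equivariant bundles on $X\times Y$ form an algebraic stack $\mathcal M$, locally of finite type \cite{HR}. At a point $\cE$, infinitesimal automorphisms, deformations and obstructions lie in $H^i(\ad\cE(-Y_\infty))^\Gamma$ for $i=0,1,2$. For $\cE=\cE_\tau$ we set
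\[
\cK=(R^1\pi_*\ad\cE)^\Gamma .
\]
The fibre of $\cK$ at $x$ is $H^1(Y_x,\ad\cE)^\Gamma$. For $x\notin D_\tau$ this space vanishes, and so does $H^0(Y_x,\ad\cE)^\Gamma\cong\fg^\Gamma$. Since the Euler characteristic is constant, we have
\begin{equation}\label{eq:Euler}
h^0(Y_x,\ad\cE)^\Gamma=h^1(Y_x,\ad\cE)^\Gamma\qquad\text{for all } x\in X.
\end{equation}

\begin{lemma}\label{lem:Complete}
The sheaf $\cK$ has length $b$. For general $\tau$, the Kodaira-Spencer map from the tangent space of $T$ at $\tau$ to $H^0(X,\cK)$ is an isomorphism.
\end{lemma}

\begin{proof}
The sheaf $(\pi_*\ad\cE)^\Gamma$ vanishes and $\cK$ is supported on $D_\tau$. Hence the space $H^i(\ad\cE(-Y_\infty))^\Gamma$ equals $H^0(X,\cK)$ for $i=1$, and vanishes otherwise.

To find its dimension we average the character of $\Gamma$ on $\sum(-1)^iH^i(\ad\cE(-Y_\infty))$. At the identity its value is $-60b$, by Riemann-Roch. An element $\gamma\ne1$ fixes two horizontal lines, whose normal bundles are trivial. On each of them it reduces the structure group of $\cE$ to the centralizer of $\gamma$ in $G$. This group is connected and semisimple by Lemma \ref{lem:Eigen}, so all eigenbundles of $\gamma$ in $\ad\cE$ have degree zero. After twisting by $\cO(-Y_\infty)$ they have Euler characteristic zero. By the holomorphic Lefschetz formula the character vanishes at $\gamma$. The average is thus $-b$.

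It follows that $\mathcal M$ is smooth of dimension $b$ at $\cE_\tau$. By $(*)$ this point has no automorphisms. The map $T\to\mathcal M$ has finite fibres by Proposition \ref{prop:Family}, and $\dim T=b$. In characteristic zero it is therefore generically \'etale.
\end{proof}

\subsection{Moving the branch points}

\begin{proposition}\label{prop:Branch}
On a dense open subset of $T$, the set $D_\tau$ has exactly $b$ elements, and $\tau\mapsto D_\tau$ is an \'etale map to $\Conf_b$.
\end{proposition}

\begin{proof}
Let $Z\subset X\times T$ be the reduced closed set of pairs $(x,\tau)$ with $x\in D_\tau$. It is finite over $T$. After shrinking $T$ we may assume that Lemma \ref{lem:Complete} applies everywhere, that $Z\to T$ is \'etale, and that $h^0(Y_x,\ad\cE_\tau)^\Gamma$ is locally constant on $Z$.

Fix $(x,\tau)\in Z$. The restrictions to vertical lines form a family over $X\times T$, with Kodaira-Spencer map
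\[
\kappa\colon T_{(x,\tau)}(X\times T)\to H^1(Y_x,\ad\cE_\tau)^\Gamma .
\]
Choose a section $\xi$ on $Y_x$ as in Lemma \ref{lem:Xi}. It extends to first order in a direction $v$ if and only if $[\xi,\kappa(v)]=0$, that is, if and only if $\kappa(v)=0$. By Grauert's theorem $\xi$ extends locally along $Z$. Hence $\kappa$ vanishes on the tangent space of $Z$. Regarding $x$ as a local function of $\tau$, we obtain
\begin{equation}\label{eq:KS}
\kappa(v)=-dx(v)\,\kappa(\partial_t)\qquad\text{for all $v$ tangent to $T$.}
\end{equation}

By Lemma \ref{lem:Complete} the left-hand side ranges over the whole fibre of $\cK$ at $x$. This fibre is non-zero, by \eqref{eq:Euler} and because $\xi\ne0$. We conclude that both numbers in \eqref{eq:Euler} equal $1$, and that $\kappa(\partial_t)\ne0$.

Near $x$ the complex $(R\pi_*\ad\cE_\tau)^\Gamma$ is thus represented by a single function $f\colon\cO\to\cO$ with $f(x)=0$. Since $\xi$ does not extend to first order in the direction $\partial_t$, this zero is simple. So $\cK$ has length one at each point of $D_\tau$, and there are exactly $b$ such points $x_1,\dots,x_b$. By \eqref{eq:KS}, the isomorphism of Lemma \ref{lem:Complete} is given by $(dx_1,\dots,dx_b)$ in a suitable basis.
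\end{proof}

\subsection{The monodromy}

\begin{proposition}\label{prop:Monodromy}
If $D_\tau$ has $b$ elements, then the monodromy of the associated covering is given by a tuple in $\Omega_b$.
\end{proposition}

\begin{proof}
A vertical jumping line of type $\theta$ has weight at least $60$ by Lemma \ref{lem:Local}, and any other has weight at least $92$. There are $b$ of them, with total weight $60b$. Hence all have type $\theta$ and weight $60$. By Lemma \ref{lem:Local}(1) all local monodromies are reflections. In particular reflections exist, and by Lemma \ref{lem:Class} they are the transpositions of $S_6$. The product of the local monodromies is $1$, since the covering is unramified at $\infty$.

It remains to see that they generate $S_6$. If not, then the group $H$ that they generate is intransitive, being generated by transpositions. Choose a local monodromy $a$ and let $I\subsetneq\{1,\dots,6\}$ be the $H$-orbit that contains its two letters. The element $m_I\in M$ of Lemma \ref{lem:Gram} is fixed by $H$.

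Choose a horizontal line $X_y$ on which $\cE_\tau$ is trivial, and a nilpotent matrix $n$ with image $y$. Then $m_I(n)$ defines a flat section of $\ad\cE_\tau$ over $(X\smallsetminus D_\tau)\times\{y\}$. By Lemma \ref{lem:Local}(3) it extends to all of $X_y$. A section of a trivial bundle on $\PP^1$ is constant, so all its values are conjugate. The same lemma now gives $\langle m_I,\iota_a\rangle=0$, which contradicts Lemma \ref{lem:Gram}.
\end{proof}

\subsection{Rationality}

We can now prove Theorem \ref{thm:Main} in a more precise form.

\begin{theorem}\label{thm:Precise}
For every $b>0$ of the form \eqref{eq:b}, the variety $\Hur_b$ is birational to
\[
\Sym^k(W/\Gamma)\times\Sym^{\rho_2}(\C\times N_2)\times\Sym^{\rho_3}(\C\times N_3)\times\Sym^{\rho_5}(\C\times N_5).
\]
In particular it is rational.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:Branch} and \ref{prop:Monodromy}, we have a map $T^\circ\to\Hur_b$ on a dense open $\Pi$-stable subset of $T$. It is a continuous lift of the \'etale map $T^\circ\to\Conf_b$ to a finite \'etale covering, so it is itself algebraic and \'etale. Since $\Hur_b$ is irreducible, it is dominant. It is constant on $\Pi$-orbits.

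Suppose that $\tau$ and $\tau'$ have the same image. By \eqref{eq:Flat}, the framed equivariant bundles $\cE_\tau$ and $\cE_{\tau'}$ are isomorphic outside the vertical jumping lines. The isomorphism extends by Lemma \ref{lem:Local}(2), so $\tau'\in\Pi\tau$ by Proposition \ref{prop:Family}. Thus $T^\circ/\Pi\to\Hur_b$ is injective and dominant, hence birational.

The quotient $T^\circ/\Pi$ is open in the displayed product. The varieties $W/\Gamma$ and $N_r$ are rational by Lemmas \ref{lem:Rational} and \ref{lem:Eigen}, and symmetric powers of rational varieties are rational by Mattuck's theorem \cite{Mattuck}.
\end{proof}

Finally, the thirty numbers $15\rho_2+10\rho_3+6\rho_5$ represent all residues modulo $30$, and the largest of them is $59$. Hence every even $b\ge60$ has the form \eqref{eq:b}. This covers all genera $g\ge25$.

\section{Examples and applications}\label{sec:Examples}

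When $b=60/r$, Theorem \ref{thm:Precise} identifies $\Hur_b$ birationally with $\C\times N_r$. The affine group of $X$ translates $w$ and rescales $(w,e)$, so the quotient is the flag variety $\PP(N_r)$. In the first two cases this can be compared with known descriptions.

\begin{example}[genus $1$]
For $b=12$ we obtain $\PP^4\times\Gr(2,5)$. On the other hand, a covering with numbered fibre is a curve of genus one with six marked points, together with a function having simple poles there. Up to affine transformations the function is given by its residues, which form a point of $\PP^4$. The moduli space $\mathcal M_{1,6}$ is indeed birational to $\Gr(2,5)$, see Lekili--Polishchuk \cite{LP}.
\end{example}

\begin{example}[genus $5$]
For $b=20$ we obtain $\Gr(3,9)$. Six general points on a curve of genus five move in a unique pencil, so this should be a model of $\mathcal M_{5,6}$. In the canonical embedding the six points form a projective frame of $\PP^4$. The quadrics through them form a space of dimension nine, and the curve is cut out by a subspace of dimension three.
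\end{example}

\begin{example}[genera $10$ and $29$]
For $b=30$ we obtain the spinor variety of $D_8$. The first genus missing from \eqref{eq:Geiss} is $g=29$. Here $b=68=20+4\cdot12$, and $\Hur_{68}$ is birational to $\C\times N_3\times\Sym^4(\C\times N_5)$.
\end{example}

We also note a consequence for the Yang-Baxter representation from which we started. Its summand $\C\Omega_b\subset(\C Q_6)^{\otimes b}$ satisfies $H^p(B_b;\C\Omega_b)=H^p(\Hur_b;\C)$, and this group carries a mixed Hodge structure.

\begin{corollary}
For even $b\ge60$ and $p>0$, the group $H^p(B_b;\C\Omega_b)$ has no component of Hodge type $(p,0)$.
\end{corollary}

\begin{proof}
The part of weight $p$ is a quotient of the cohomology of a smooth compactification. A smooth projective rational variety has no non-zero holomorphic $p$-forms.
\end{proof}

\section{Open questions}\label{sec:Questions}

\subsection{From six to seven letters}

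The factor $6-|I|$ in Lemma \ref{lem:Gram} suggests that six letters are a limiting case, comparable to an affine Dynkin diagram. Our method says nothing about higher degrees.

\begin{question}
For fixed $n\ge7$, is the Hurwitz space $\mathcal H_{g,n}$ unirational for only finitely many $g$?
\end{question}

\subsection{From Hurwitz spaces to Nichols algebras}

The sign cocycle of Fomin and Kirillov \cite{FK} is a diagonal deformation of $c_{Q_6}$ over the $2$-adic integers, in the sense of \cite{Eisermann}. Our construction was suggested by the first terms of the Hilbert series of their algebra,
\[
1+15t+125t^2+765t^3+3831t^4+16605t^5+64432t^6+\cdots .
\]
These agree with the expansion of
\begin{equation}\label{eq:Guess}
\prod_{j\ge1}\frac{(1-t^{2j})^8(1-t^{3j})^4(1-t^{5j})^2}{(1-t^j)^{14}}\prod_{\gcd(j,30)=1}(1+t^j).
\end{equation}
Here $14=\dim M$, and the elements $\gamma_2,\gamma_3,\gamma_5$ have traces $-8,-4,-2$ on $\fg$. We have no proof that the agreement has a structural cause.

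\begin{question}
Is \eqref{eq:Guess} the Hilbert series of the Nichols algebra of this Yang-Baxter operator?
\end{question}

\end{document}
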